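\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\oM}{\overline{M}}
\numberwithin{equation}{section}

\title{Exotic vanishing cycles and the Lagrangian knot problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the affine surface $x^2+y^3+z^8=1$ contains infinitely many Lagrangian spheres that are all topologically isotopic, while no two are smoothly isotopic. These spheres are vanishing cycles. More generally, every homologically essential closed orientable Lagrangian surface in this manifold belongs to such an infinite family, and every genus occurs. The proof adapts the method of You and Zhang, who follow a Poincar\'e residue form along the monodromy to compute the spin number. When $b^+=2$, the resulting loop has an integer winding number, which wall-crossing turns into a nonzero one-parameter Seiberg--Witten invariant.
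\end{abstract}

\section{Introduction}

The Lagrangian knot problem of Eliashberg and Polterovich \cite{EP97} asks to what extent a Lagrangian surface in a symplectic four-manifold can be knotted. We consider the form of the problem that is special to dimension four. Call two embedded surfaces \emph{exotic} if they are topologically ambiently isotopic but not smoothly isotopic. Can two Lagrangian spheres be exotic? Can two closed Lagrangian surfaces of higher genus?

For spheres, the main known results point towards smooth uniqueness. Uniqueness theorems hold in $T^*S^2$ \cite{EP93}, in $S^2\times S^2$ \cite{Hind}, in other rational surfaces \cite{LW,BLW}, and in the $A_n$ Milnor fibers \cite{Wu}. The symplectically knotted spheres of Seidel \cite{Sei99} are all smoothly isotopic.

Let $M_8=\{x^2+y^3+z^8=1\}\subset\C^3$, with the restriction of the standard symplectic form. It is simply connected. Our main result answers both questions.

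\begin{thm}\label{thm:main}
Let $\Sigma\subset M_8$ be a closed connected orientable Lagrangian surface with nonzero homology class. There is a compactly supported symplectomorphism $f$ of $M_8$ such that
\begin{itemize}
\item $f$ is isotopic to the identity through compactly supported homeomorphisms,
\item no two of the Lagrangian surfaces $f^j(\Sigma)$, $j\in\Z$, are smoothly isotopic.
\end{itemize}
Such surfaces $\Sigma$ exist in every genus $g\ge0$. If $\Sigma$ is a vanishing cycle, then so is every $f^j(\Sigma)$.
\end{thm}

Since $\Sigma\cdot\Sigma=2g-2$, the homological assumption is automatic unless $\Sigma$ is a torus.

Infinite families of homologous Lagrangian \emph{tori} that are not smoothly isotopic were found by Vidussi \cite{Vid} and by Fintushel and Stern \cite{FS}. Among surfaces with boundary, there are non-isotopic Lagrangian discs with a common boundary \cite{LT}, which can be capped off to spheres by a Weinstein handle, and there are exotic holomorphic discs \cite{Hay}. Exotic closed surfaces with no Lagrangian condition have been detected by gauge theory for families in \cite{AKMR,Bar24,KMT}. To our knowledge, no exotic pair of closed Lagrangian surfaces of genus different from one was known. The surfaces in Theorem \ref{thm:main} are related by symplectomorphisms, so no invariant of their complements can separate them.

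The proof also gives information on the \emph{geometric monodromy group} $\Theta$, the subgroup of the compactly supported smooth mapping class group generated by the Dehn--Seidel twists on vanishing cycles. Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM1,KLMM2} showed that the kernel of its action on homology contains a copy of $\Z$. For $M_8$ this kernel is much larger.

\begin{thm}\label{thm:monodromy}
The kernel of $\Theta\to\mathrm{Aut}\,H_2(M_8;\Z)$ surjects onto a free abelian group of infinite rank.
\end{thm}

The main tool comes from the work of You and Zhang \cite{YZ} on the spin number of \cite{KLMM3}. They frame the positive part of the cohomology of a Brieskorn--Pham surface by Poincar\'e residue forms, and observe that the monodromy rotates this frame through angles given by the spectral numbers. This yields a loop in $\mathrm{SO}(b^+)$, whose parity they use. We apply the idea to $x^2+y^3+z^7$, where $b^+=2$ and the loop has an integer winding number. Let $\oM_7$ be the Milnor fiber of this singularity and $\psi$ its monodromy, which has order $42$ on homology. Let $\theta_c$ be the one-parameter Seiberg--Witten invariant recalled in Section \ref{sec:sw}.

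\begin{thm}\label{thm:spin}
Let $Z$ be a closed simply connected oriented smooth four-manifold with $b^+(Z)=2$ that contains $\oM_7$, with its complex orientation. Let $c\in H^2(Z;\Z)$ be a characteristic class of Seiberg--Witten expected dimension $-1$ that vanishes on $\oM_7$. Then
\[
\theta_c(\psi^{42})\equiv\pm1\pmod{42}.
\]
\end{thm}

The diffeomorphism $\psi^{42}$ is the boundary Dehn twist of $\oM_7$. Its family invariant was first studied in \cite{KLMM1}, by a gluing argument in monopole Floer homology, and it was shown there to have infinite order. Our proof of Theorem \ref{thm:spin} needs only the residue form and wall-crossing.

The new observation is that one can arrange $\oM_7\subset M_8\subset Z$ and choose $c$ to vanish on $\oM_7$ but \emph{not} on $M_8$. The monodromy of $M_8$ then moves $c$ along an unbounded orbit, and this obstructs isotopies of surfaces. For spheres we use reflections, as in \cite{AKMR}. For positive genus we adapt the adjunction argument of Baraglia \cite{Bar24}. Deducing infinite generation from an infinite orbit of characteristic classes is an idea from \cite{Bar23,Kon}.

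\begin{rmk}
As in \cite{Sei99}, the ambient manifold is an affine surface. A closed symplectic manifold containing a Milnor fiber of $x^2+y^3+z^8$ symplectically has $b^+\ge3$, so our argument does not apply to it. We make no claim about closed ambient manifolds.
\end{rmk}

Section \ref{sec:pre} collects facts on Brieskorn--Pham surfaces, and Section \ref{sec:sw} sets up the invariants $\theta_c$. Theorem \ref{thm:spin} is proved in Section \ref{sec:spin}. Section \ref{sec:closed} embeds $M_8$ in a closed manifold with $b^+=2$. Section \ref{sec:obs} derives the obstruction to smooth isotopy, and Section \ref{sec:lag} finishes the proofs of Theorems \ref{thm:main} and \ref{thm:monodromy}.

\section{Preliminary}\label{sec:pre}

\begin{defn}
For $n=7,8$, let
\[
M_n:=\{(x,y,z)\in\C^3\mid x^2+y^3+z^n=1\},\qquad L_n:=H_2(M_n;\Z),
\]
and let $\oM_n$ be the intersection of $M_n$ with a large closed ball.
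\end{defn}

By weighted homogeneity, $\oM_n$ is a Liouville domain deformation equivalent to the Milnor fiber of $x^2+y^3+z^n$, and $M_n$ is diffeomorphic to its interior. A Lagrangian sphere $S$ has a Dehn--Seidel twist $\tau_S$. This is a symplectomorphism supported in an arbitrarily small neighborhood of $S$, and it acts on homology by
\begin{equation}\label{equ:PL}
(\tau_S)_*a=a+(a\cdot S)[S].
\end{equation}
The following facts are classical; see \cite{AGV}.

\begin{prop}\label{prop:classical}
The manifolds $M_7$ and $M_8$ are simply connected, and
\begin{itemize}
\item $L_7$ is even and unimodular of signature $(2,10)$, and $L_8$ is even and nondegenerate of signature $(2,12)$,
\item a distinguished collection of Lagrangian vanishing spheres gives a basis of $L_n$ with connected intersection graph,
\item the ordered product of the twists on these spheres acts on $L_n$ as the monodromy. For $n=7$, this action is induced, up to inversion, by
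\[
m(x,y,z)=(-x,\ \mathrm{e}^{2\pi\mathrm{i}/3}y,\ \mathrm{e}^{2\pi\mathrm{i}/7}z).
\]
\end{itemize}
\end{prop}

\textbf{We first define the symplectomorphism that produces the knotting.} For $s\neq 0$, the polynomial $x^2+y^3+z^8+sz^7$ has a singularity of type $x^2+y^3+z^7$ at the origin. An adjacency of singularities gives an exact symplectic embedding of the smaller Milnor fiber into the completion of the larger one \cite[Section 9]{Kea14}. After applying the Liouville flow, we regard $\oM_7$ as a subdomain of $M_8$, with its symplectic form rescaled by a constant. Morsifying the above polynomial gives a distinguished collection $S_1,\ldots,S_{14}$ in $M_8$ whose first twelve members form a distinguished collection in $\oM_7$.

Let $G$ be the group of symplectomorphisms of $M_8$ generated by $\tau_{S_1},\ldots,\tau_{S_{14}}$. Its image in the compactly supported smooth mapping class group is $\Theta$. By a \emph{vanishing cycle} we mean a sphere Hamiltonian isotopic to $h(S_i)$ for some $h\in G$ and some $i$. Set
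\[
\psi:=\tau_{S_1}\circ\cdots\circ\tau_{S_{12}},\qquad \varphi:=\psi^{42}\in G.
\]
Both maps are supported in the interior of $\oM_7$. Since $m^{42}=\mathrm{id}$, the map $\varphi$ acts trivially on $L_7$.

\begin{thm}[\cite{OP}]\label{thm:OP}
Let $W$ be a compact simply connected four-manifold whose boundary is an integral homology sphere. A homeomorphism of $W$ that fixes $\partial W$ pointwise and acts trivially on $H_2(W;\Z)$ is topologically isotopic to the identity relative to $\partial W$.
\end{thm}

Since $L_7$ is unimodular, this theorem applies to $\varphi$ on $\oM_7$.

\textbf{We also need to know that the orbits of $G$ on homology are large.}

\begin{lem}\label{lem:orbit}
For nonzero $u\in L_8\otimes\R$ and nonzero $v\in L_8$, the set $\{u\cdot h_*v\mid h\in G\}$ is unbounded.
\end{lem}

\begin{proof}
The representation $L_8\otimes\R$ of $G$ is irreducible. Indeed, a nonzero invariant subspace pairs nontrivially with some $[S_i]$, so it contains $[S_i]$ by \eqref{equ:PL}. It then contains all the $[S_j]$, because the intersection graph is connected. In particular, the orbits $Gu$ and $Gv$ both span.

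Suppose that the set is bounded. Then all pairings between $Gu$ and $Gv$ are bounded. Hence $Gv$ is a bounded subset of a lattice, and is finite. So $G$ acts through a finite group and preserves a Euclidean inner product. The intersection form is given by an operator that is self-adjoint for this inner product and commutes with $G$. The sum of its positive eigenspaces is an invariant plane, contradicting irreducibility.
\end{proof}

\section{One-parameter Seiberg--Witten invariants}\label{sec:sw}

This section recalls the invariant of Ruberman \cite{Rub}, in the form it takes for $b^+=2$; compare \cite{Bar23}. Throughout, $Z$ is a closed simply connected oriented smooth four-manifold with $b^+(Z)=2$. We identify $H_2(Z)$ with $H^2(Z)$, and spin$^c$ structures with characteristic classes. Those of expected dimension $-1$ form the set
\[
\mathcal C(Z):=\{c\text{ characteristic}\mid c^2=2\chi(Z)+3\sigma(Z)-4\}.
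\]

The positive definite planes in $H^2(Z;\R)$ form a contractible space, and we orient them coherently. For such a plane $P$, write $a^+_P$ for the orthogonal projection of a class $a$ to $P$. The cone
\[
\Omega:=\{a\in H^2(Z;\R)\mid a^2>0\}
\]
deformation retracts onto $P-\{0\}$, so it has the homotopy type of a circle. A Riemannian metric $\mathsf g$ determines the positive plane $H^+_{\mathsf g}$ of self-dual harmonic forms, and we write $a^+_{\mathsf g}$ for the projection to it.

A parameter for the Seiberg--Witten equations is a pair $b=(\mathsf g,\eta)$, where $\eta$ is a $\mathsf g$-self-dual two-form. For $c\in\mathcal C(Z)$, reducible solutions exist exactly when
\[
p_c(b):=2\pi c^+_{\mathsf g}-[\eta]_{\mathsf g}\in H^+_{\mathsf g}
\]
vanishes. Here $[\eta]_{\mathsf g}$ is the harmonic part of $\eta$. Let $\Pi_c$ be the space of parameters with $p_c(b)\ne0$. It fibers over the contractible space of metrics, so
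\[
p_c:\Pi_c\to\Omega
\]
is a homotopy equivalence. Call $b\in\Pi_c$ \emph{regular} if the equations have no solution at $b$. Generic parameters are regular, since the expected dimension is negative.

\begin{thm}[\cite{Rub,LL}]\label{thm:count}
Let $c\in\mathcal C(Z)$ and let $\gamma$ be a path in $\Pi_c$ with regular endpoints. The signed count of solutions along a generic perturbation of $\gamma$ is an integer $n_c(\gamma)$ with the following properties.
\begin{enumerate}
\item It depends only on the homotopy class of $\gamma$ in $\Pi_c$ relative to the endpoints. It is additive under concatenation, and it is zero if there are no solutions along $\gamma$.
\item If a diffeomorphism $h$ preserves the orientations of $Z$ and of the positive planes, then $n_{h_*c}(h_*\gamma)=n_c(\gamma)$.
\item (Wall-crossing.) If $\gamma$ is a loop generating $\pi_1\Pi_c\cong\Z$, then $n_c(\gamma)=\pm1$.
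\end{enumerate}
\end{thm}

We also use the standard curvature estimate; see \cite{LeB}. If the equations for $c$ have a solution at $(\mathsf g,0)$, then
\begin{equation}\label{equ:curv}
32\pi^2(c^+_{\mathsf g})^2\le\int_Z s_{\mathsf g}^2\,\dd\mathrm{vol}_{\mathsf g},
\end{equation}
where $s_{\mathsf g}$ is the scalar curvature.

\begin{defn}\label{def:theta}
Let $f$ be a diffeomorphism of $Z$ acting trivially on homology, and let $c\in\mathcal C(Z)$. Choose a regular $b\in\Pi_c$, and note that $p_c(f_*b)=p_c(b)$. Choose a path $\gamma$ in $\Pi_c$ from $b$ to $f_*b$ such that the loop $p_c\circ\gamma$ is null-homotopic in $\Omega$. Define
\[
\theta_c(f):=n_c(\gamma).
\]
\end{defn}

Let $\mathcal T(Z)$ be the group of smooth isotopy classes of diffeomorphisms acting trivially on homology.

\begin{prop}\label{prop:theta}
Each $\theta_c$ is a well-defined homomorphism $\mathcal T(Z)\to\Z$. Moreover,
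\begin{enumerate}
\item $\theta_{h_*c}(hfh^{-1})=\theta_c(f)$ for $h$ as in Theorem \ref{thm:count}(2),
\item for fixed $f$, only finitely many $c\in\mathcal C(Z)$ have $\theta_c(f)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
For a given $b$, the path $\gamma$ is unique up to homotopy. If $\delta$ joins $b$ to another regular parameter $b'$, then $\delta^{-1}\cdot\gamma\cdot f_*\delta$ is an admissible path for $b'$, and the contributions of $\delta^{-1}$ and $f_*\delta$ cancel. If $\gamma$ and $\gamma'$ are admissible for $f$ and $f'$, then $\gamma\cdot f_*\gamma'$ is admissible for $ff'$, which gives additivity. If $f_t$ is an isotopy from the identity to $f$, then along $(f_t)_*b$ the map $p_c$ is constant and there are no solutions, so $\theta_c(f)=0$. Statement (1) follows from Theorem \ref{thm:count}(2).

For (2), take a path of metrics $\mathsf g_t$ with $\mathsf g_1=f_*\mathsf g_0$, and set $\gamma(t)=(\mathsf g_t,0)$. The loop of planes $H^+_{\mathsf g_t}$ is null-homotopic inside a compact set $\mathcal D$ of positive planes. The quadratic forms $a\mapsto 2(a^+_P)^2-a^2$ are positive definite, uniformly for $P\in\mathcal D$. Since $c^2$ is constant on $\mathcal C(Z)$, the number $\min_{P\in\mathcal D}(c^+_P)^2$ exceeds any given bound for all but finitely many $c$. When it is positive, $\gamma$ lies in $\Pi_c$ and $p_c\circ\gamma$ is null-homotopic. When it is large, \eqref{equ:curv} excludes solutions along $\gamma$. In that case $\theta_c(f)=0$.
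\end{proof}

\section{An integral spin number formula}\label{sec:spin}

We now prove Theorem \ref{thm:spin}. The next lemma is the case $(2,3,7)$ of the residue frame in \cite{YZ}. We include a short proof for this case.

\begin{lem}\label{lem:residue}
Let $\omega=\dd y\wedge\dd z/(2x)$ be the Poincar\'e residue form on $M_7$, and regard $[\omega]$ as an element of $L_7\otimes\C$. Then $\mathrm{Re}[\omega]$ and $\mathrm{Im}[\omega]$ span a positive definite plane $P$, and $\psi_*$ rotates $P$ through the angle $\pm2\pi/42$.
\end{lem}

\begin{proof}
The equation $x^2=-y^3+1-z^7$ is a Weierstrass equation over the $z$-line. The corresponding minimal elliptic surface has seven cuspidal fibers and a fiber of type $II^*$ at infinity, so it is a K3 surface. The manifold $M_7$ is the complement of the zero section and the fiber at infinity, and $\omega$ extends to the holomorphic volume form.

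The ten removed curves span a nondegenerate lattice of rank $10$. The unimodular lattice $L_7$ has rank $12$ and is orthogonal to them, so it is their orthogonal complement. A holomorphic two-form has zero periods on complex curves. Hence the class of the extended form lies in $L_7\otimes\C$, and
\[
[\omega]^2=0,\qquad[\omega]\cdot[\overline\omega]>0.
\]
Thus the real and imaginary parts of $[\omega]$ are orthogonal and have the same positive square. Finally,
\[
m^*\omega=\mathrm{e}^{2\pi\mathrm{i}(\frac13+\frac17-\frac12)}\omega=\mathrm{e}^{-2\pi\mathrm{i}/42}\omega,
\]
and Proposition \ref{prop:classical} gives the last assertion.
\end{proof}

Following \cite{YZ}, we use the \textbf{weighted path}
\[
\rho(t):=\mathrm{Re}\big(\mathrm{e}^{\pm2\pi\mathrm{i}t/42}[\omega]\big),\qquad 0\le t\le1,
\]
with the sign chosen so that $\rho(1)=\psi_*\rho(0)$. The paths $\rho,\psi_*\rho,\ldots,\psi_*^{41}\rho$ concatenate to a loop that winds once around the origin of $P$. This winding number is an integer lift of the spin number. Up to sign it is $42$ times the spectral genus $1-(\frac12+\frac13+\frac17)$.

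\begin{proof}[Proof of Theorem \ref{thm:spin}]
Extend $\psi$ by the identity to $Z$. We have $H^2(Z;\Z)=L_7\oplus L_7^\perp$, and $\psi$ acts trivially on the second summand by \eqref{equ:PL}. So $\psi_*c=c$ and $\varphi=\psi^{42}\in\mathcal T(Z)$. Because $b^+(Z)=2$, the inclusion $P-\{0\}\subset\Omega$ is a homotopy equivalence. Since $\psi_*$ rotates $P$, it preserves the orientation of the positive planes.

Choose a regular $b\in\Pi_c$ and a path $\delta$ in $\Omega$ from $\rho(0)$ to $p_c(b)$. As $p_c$ is a homotopy equivalence, there is a path $\gamma$ in $\Pi_c$ from $b$ to $\psi_*b$ with
\[
p_c\circ\gamma\simeq\delta^{-1}\cdot\rho\cdot\psi_*\delta
\]
relative to the endpoints. The concatenation
\[
\Gamma:=\gamma\cdot\psi_*\gamma\cdots\psi_*^{41}\gamma
\]
joins $b$ to $\varphi_*b$, and $n_c(\Gamma)=42\,n_c(\gamma)$ by Theorem \ref{thm:count}(1) and (2).

The loop $p_c\circ\Gamma$ is freely homotopic to $\rho\cdot\psi_*\rho\cdots\psi_*^{41}\rho$, so it generates $\pi_1\Omega$. To obtain an admissible path for Definition \ref{def:theta}, we must therefore follow $\Gamma$ by a loop that generates $\pi_1\Pi_c$. By wall-crossing,
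\[
\theta_c(\varphi)=42\,n_c(\gamma)\pm1.\qedhere
\]
\end{proof}

\section{A closed four-manifold containing the Brieskorn--Pham surface}\label{sec:closed}

To apply Theorem \ref{thm:spin} to surfaces in $M_8$, we must close up $M_8$ without increasing $b^+$.

\begin{prop}\label{prop:X}
There are a closed simply connected oriented smooth four-manifold $X\supset M_8$ with $b^+(X)=2$ and a class $c\in\mathcal C(X)$ that is orthogonal to $L_7$ but not to $L_8$.
\end{prop}

\begin{proof}
By the lemma below, $\partial\oM_8$ is the oriented boundary of the trace $W$ of $+3$-surgery on a knot. Set $X:=\oM_8\cup(-W)$. Both pieces are simply connected, so $X$ is too. Attaching an open collar to $\oM_8$ identifies $M_8$ with an open subset of $X$.

The rational intersection form of $X$ is that of $L_8\oplus\langle-3\rangle$. Hence
\[
b^+(X)=2,\qquad b^-(X)=13,\qquad\chi(X)=17,\qquad\sigma(X)=-11.
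\]
Write $H^2(X;\Z)=L_7\oplus\Lambda$. The lattice $\Lambda$ is negative definite and unimodular of rank $3$, so it has an orthogonal basis $e_1,e_2,e_3$ with $e_i^2=-1$.

Since $L_7$ is even, the eight classes $\pm e_1\pm e_2\pm e_3$ are characteristic. Their square is $-3=2\cdot17+3\cdot(-11)-4$, so they lie in $\mathcal C(X)$. They span $\Lambda\otimes\Q$, and $L_8\cap\Lambda$ has rank $2$. Therefore one of them is not orthogonal to $L_8$.
\end{proof}

\begin{lem}
As an oriented manifold, $\partial\oM_8$ is $+3$-surgery on a knot in $S^3$.
\end{lem}

\begin{proof}
The polynomial $x^2+y^3+z^8$ has weights $(12,8,3)$ and degree $24$. Its link is Seifert fibered over the sphere, with multiplicities $(3,3,4)$ and Euler number $-\frac1{12}$. The resolution graph is a central $(-1)$-vertex with three leaves of weights $-3,-3,-4$.

Blow down the central vertex. This presents $\partial\oM_8$ as surgery on the closure $\mathcal L$ of the full twist
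\[
(\sigma_1\sigma_2)^3=\sigma_1^2\,\sigma_2\,\sigma_1^2\,\sigma_2,
\qquad\text{with linking matrix}\quad
Q=\begin{pmatrix}-2&1&1\\1&-2&1\\1&1&-3\end{pmatrix}.
\]
The matrix $Q$ is negative definite and $\det Q=-3$.

The second factor $\sigma_1^2$ is a clasp between the first and third components. Changing one of its crossings leaves the closure of $\sigma_1^2\sigma_2^2$, which is a linear chain $\mathcal L_0$ of three unknots. Give $\mathcal L_0$ the framings $-1,-2,-2$. Let $K$ be the crossing circle at the changed crossing whose linking numbers with $\mathcal L_0$ are $(1,0,-1)$, and give it framing $+1$. Blowing down $K$ restores the positive crossing and lowers the first and third framings by one. The result is the framed link $\mathcal L$.

So $\partial\oM_8$ is surgery on $\mathcal L_0\cup K$, and the linking matrix of this link is congruent to $Q\oplus\langle1\rangle$. On the other hand, the three components of $\mathcal L_0$ can be blown down successively as $(-1)$-framed unknots. This leaves a single knot with some framing $r$, where $\langle-1\rangle^{\oplus3}\oplus\langle r\rangle\cong Q\oplus\langle1\rangle$. Comparing determinants gives $r=3$.
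\end{proof}

From now on, $X$ and $c$ are fixed as in Proposition \ref{prop:X}. Compactly supported diffeomorphisms of $M_8$ are extended to $X$ by the identity.

\section{An obstruction to smooth isotopy}\label{sec:obs}

This section shows that the powers of $\varphi$ move every surface that has the self-intersection of a Lagrangian and a large pairing with $c$. Isotopies of surfaces are not required to respect parametrizations.

\begin{thm}\label{thm:obs}
There is a constant $C\geq 0$ with the following property. Let $\Sigma\subset X$ be a closed connected oriented smoothly embedded surface of genus $g$ with
\[
\Sigma\cdot\Sigma=2g-2,\qquad|c\cdot\Sigma|>C.
\]
Then $\varphi^j(\Sigma)$ is not smoothly isotopic to $\Sigma$ in $X$ for any $j\ne0$.
\end{thm}

For positive genus we use the following vanishing result. Its proof is the neck-stretching argument of Kronheimer and Mrowka \cite{KM}, used for families in \cite{Bar24}. Because $b^+=2$, we must also check the winding condition in Definition \ref{def:theta}.

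\begin{lem}\label{lem:adj}
Let $Z$ be as in Section \ref{sec:sw} and let $c'\in\mathcal C(Z)$. Let $F\subset Z$ be a closed connected oriented surface of genus $g\ge1$ with $F\cdot F=0$ and $c'\cdot F>2g-2$. If a diffeomorphism $f$ acts trivially on homology and $f(F)=F$, then $\theta_{c'}(f)=0$.
\end{lem}

\begin{proof}
The class $[F]$ is nonzero, so $f$ preserves the orientations of $F$ and of its normal bundle. After an isotopy, $f$ has the form $(q,w)\mapsto(f(q),u(q)w)$ on a tubular neighborhood $F\times D^2$, for some map $u:F\to U(1)$.

On the boundary $Y=F\times\R/\Z$, consider the metrics
\[
\mathsf g_F+\beta^2,\qquad\beta=\dd\vartheta+\alpha,
\]
where $\mathsf g_F$ has constant curvature and area one, and $\alpha$ is a closed one-form on $F$. These metrics form a path connected family preserved by $f$. Each is locally a product, with volume one and scalar curvature $-4\pi(2g-2)$.

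Choose a path of metrics $\mathsf g_t$ on $Z$ with $\mathsf g_1=f_*\mathsf g_0$, each of which is cylindrical near $Y$ with cross-section in this family. Stretch the cylinder to length $T$. Stretching commutes with $f$, and we keep the notation $\mathsf g_t$. Uniformly in $t$,
\begin{equation}\label{equ:scal}
\int_Z s_{\mathsf g_t}^2\,\dd\mathrm{vol}=16\pi^2(2g-2)^2T+O(1).
\end{equation}

Let $a\in H^2(Z;\R)$ have $\mathsf g_t$-harmonic representative $\xi$. The restriction of $a$ to $Y$ is pulled back from $F$, so $\int_Y\xi\wedge\beta=\pm a\cdot F$ on each cross-section. Since $|\beta|=1$, the Cauchy--Schwarz inequality gives $\int_Y|\xi|^2\ge(a\cdot F)^2$. Integrating along the cylinder yields
\begin{equation}\label{equ:neck}
2(a^+_{\mathsf g_t})^2-a^2=\int_Z|\xi|^2\ge T(a\cdot F)^2.
\end{equation}
Take $a=c'+\lambda[F]$ with $\lambda\ge0$. Then $a\cdot F=c'\cdot F$ and $a^2\ge(c')^2$, so
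\begin{equation}\label{equ:lower}
2\big((c'+\lambda[F])^+_{\mathsf g_t}\big)^2\ge T(c'\cdot F)^2+(c')^2.
\end{equation}

Fix a large $T$ and set $\gamma(t)=(\mathsf g_t,0)$. By \eqref{equ:lower} with $\lambda=0$, the path $\gamma$ lies in $\Pi_{c'}$. Since $c'\cdot F>2g-2$, comparison with \eqref{equ:curv} and \eqref{equ:scal} shows that there are no solutions along $\gamma$.

It remains to see that $p_{c'}\circ\gamma$ is null-homotopic. The class $[F]$ is nonzero and has square zero, so $[F]^+_P\ne0$ for every positive plane $P$. As the space of positive planes is contractible, the loop $t\mapsto[F]^+_{\mathsf g_t}$ is null-homotopic in $\Omega$. By \eqref{equ:lower}, the loops
\[
t\longmapsto\big((1-\kappa)c'+\kappa[F]\big)^+_{\mathsf g_t},\qquad0\le\kappa\le1,
\]
all lie in $\Omega$. Hence $p_{c'}\circ\gamma$ is null-homotopic as well, and $\theta_{c'}(f)=n_{c'}(\gamma)=0$.
\end{proof}

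\begin{proof}[Proof of Theorem \ref{thm:obs}]
The set
\[
A:=\{a\in\mathcal C(X)\mid\theta_a(\varphi)\ne0\}
\]
is finite by Proposition \ref{prop:theta}, and it contains $c$ by Theorem \ref{thm:spin}. Choose $C\ge 0$ so that $c+\ell v\notin A$ for every nonzero integral class $v$ and every integer $\ell$ with $|\ell|>C$.

Suppose that $\varphi^j(\Sigma)$ is smoothly isotopic to $\Sigma$, with $j\ne0$. By isotopy extension, $\varphi^j$ is isotopic to a diffeomorphism $f$ with $f(\Sigma)=\Sigma$. Since $f$ acts trivially on homology and $[\Sigma]\ne0$, it preserves the orientations of $\Sigma$ and of its normal bundle.

\textbf{The case $g=0$.} The groups $\mathrm{Diff}^+(S^2)$ and $\mathrm{Map}(S^2,\mathrm{SO}(2))$ are connected. So we may isotope $f$ to be the identity on a tubular neighborhood of $\Sigma$. As $\Sigma\cdot\Sigma=-2$, this neighborhood supports a smooth Dehn twist $\tau_\Sigma$, which then commutes with $f$. The twist acts by the reflection \eqref{equ:PL}. It fixes a positive plane pointwise, so it preserves the orientation of the positive planes. Proposition \ref{prop:theta}(1) gives
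\[
j\,\theta_{c+(c\cdot\Sigma)[\Sigma]}(\varphi)=j\,\theta_c(\varphi)\ne0.
\]
Thus $c+(c\cdot\Sigma)[\Sigma]\in A$, contrary to the choice of $C$.

\textbf{The case $g\ge1$.} Orient $\Sigma$ so that $c\cdot\Sigma>0$, and put $k=2g-2$. Fix disjoint balls $B_1,\ldots,B_k$ in $X-\oM_7$. Our assumption depends only on the isotopy class of $\Sigma$, so we may suppose that $\Sigma$ meets each ball in a standard disc. Since $\Sigma$ is connected, we may also isotope $f$, through diffeomorphisms preserving $\Sigma$, until it is the identity near the balls.

Form $Z=X\#k\overline{\mathbb{CP}}{}^2$ using these balls. Both $\varphi$ and $f$ extend to $Z$ by the identity, and the extensions act trivially on homology. The extension of $f$ preserves the proper transform $F$ of $\Sigma$, which has genus $g$. With $E_i$ the exceptional classes, we have $[F]=[\Sigma]-\sum E_i$. Set $c'=c+\sum E_i$. Then $c'\in\mathcal C(Z)$, the class $c'$ is orthogonal to $L_7$, and
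\[
F\cdot F=0,\qquad c'\cdot F=c\cdot\Sigma+k>2g-2.
\]
By Lemma \ref{lem:adj} and Theorem \ref{thm:spin},
\begin{equation}\label{equ:contra}
\theta_{c'}(f)=0,\qquad\theta_{c'}(\varphi^j)\ne0.
\end{equation}

On the other hand, $\varphi^{-j}f$ fixes the balls and is isotopic to the identity on $X$. Its mapping class relative to the balls therefore comes from $\pi_1\mathrm{Emb}(\bigsqcup B_i,X)$. The relevant component of this embedding space is homotopy equivalent to an $\mathrm{SO}(4)^k$-bundle over the ordered configuration space of $k$ points in $X$. The configuration space is simply connected, so this fundamental group is finite. Hence $\varphi^{-j}f$ has finite order in $\mathcal T(Z)$, and the integer-valued homomorphism $\theta_{c'}$ vanishes on it. This contradicts \eqref{equ:contra}.
\end{proof}

\section{Exotic Lagrangian surfaces and the geometric monodromy group}\label{sec:lag}

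We first check that Theorem \ref{thm:main} has content in every genus. Spheres are supplied by the vanishing cycles, and essential Lagrangian tori in such Milnor fibers were constructed by Keating \cite{Kea15}. The following standard use of matching cycles covers all positive genera.

\begin{prop}\label{prop:genus}
For every $g\ge1$, the manifold $M_8$ contains a closed connected orientable Lagrangian surface of genus $g$ with nonzero homology class.
\end{prop}

\begin{proof}
Deformation equivalent Liouville domains have symplectomorphic completions, and the Liouville flow carries compact Lagrangians of a completion into the domain. So we may work in any Liouville domain deformation equivalent to $\oM_8$.

Add a small multiple of $y$ to the defining polynomial and project to the $z$-line. This gives an exact Lefschetz fibration whose fiber is a once-punctured torus. It has sixteen critical values, two near each eighth root of unity. With base point $z=0$ and nearly radial vanishing paths, the vanishing cycles are $a,b,a,b,\ldots,a,b$, where $a$ and $b$ are exact curves meeting transversely once.

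Let $\gamma$ be an embedded circle through the base point that encloses the first twelve vanishing paths and none of the others. Let $\delta$ be the arc formed by the twelfth and fourteenth vanishing paths. We arrange that $\delta$ is smooth and crosses $\gamma$ transversely, at the base point only. Both halves of $\delta$ have vanishing cycle $b$. By the chain relation, the monodromy $(\tau_a\tau_b)^6$ along $\gamma$ is isotopic to the boundary twist of the fiber, so it preserves $a$ up to isotopy.

Isotopic exact curves in the fiber are Hamiltonian isotopic. As in the construction of matching cycles \cite{AMP}, \cite[Section 16]{Sei08}, we change the symplectic connection over small discs along $\gamma$ and $\delta$, and add a large multiple of an area form on the base. This preserves the Liouville deformation class. After the change, parallel transport around $\gamma$ preserves $a$, and both vanishing cycles of $\delta$ are equal to $b$. The curve $a$ then sweeps out a Lagrangian torus $T$ over $\gamma$, and $b$ sweeps out a Lagrangian sphere $R$ over $\delta$. They meet transversely at the single point $a\cap b$. In particular $[T]\ne0$, which settles the case $g=1$.

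For $g\ge2$, take $g$ disjoint Lagrangian copies of $T$, given by small multiples of a nowhere vanishing closed one-form in a Weinstein neighborhood. Each copy meets $R$ transversely once. Lagrangian surgery \cite{Pol} at these points gives an embedded Lagrangian connected sum of a sphere and $g$ tori. It has genus $g$ and self-intersection $2g-2\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ have genus $g$. Its normal bundle is isomorphic to its cotangent bundle, so $\Sigma\cdot\Sigma=2g-2$. The orthogonal projection of $c$ to $L_8\otimes\R$ is nonzero by Proposition \ref{prop:X}. By Lemma \ref{lem:orbit}, there is $h\in G$ with $|c\cdot h(\Sigma)|>C$. Set
\[
f:=h^{-1}\varphi h\in G.
\]
This is a compactly supported symplectomorphism that takes vanishing cycles to vanishing cycles. By Theorem \ref{thm:OP}, it is isotopic to the identity through homeomorphisms supported in $h^{-1}(\oM_7)$.

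Suppose that $f^i(\Sigma)$ and $f^j(\Sigma)$ are smoothly isotopic in $M_8$. Applying $hf^{-i}$ shows that $h(\Sigma)$ and $\varphi^{j-i}(h(\Sigma))$ are smoothly isotopic in $M_8$, and hence in $X$. Theorem \ref{thm:obs} forces $i=j$. The existence statement follows from Proposition \ref{prop:genus} and the existence of vanishing cycles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monodromy}]
Let $N$ be the kernel in question. Its elements act trivially on $H_2(X;\Q)=H_2(\oM_8;\Q)\oplus H_2(W;\Q)$, so they define elements of $\mathcal T(X)$. By Proposition \ref{prop:theta}, there is a homomorphism
\[
\theta=(\theta_a)_{a\in\mathcal C(X)}:N\longrightarrow\bigoplus_{\mathcal C(X)}\Z.
\]
For every $h\in G$, the element $h\varphi h^{-1}$ lies in $N$ and satisfies $\theta_{h_*c}(h\varphi h^{-1})=\theta_c(\varphi)\ne0$. The orbit of $c$ under $G$ is infinite by Lemma \ref{lem:orbit}. So the image of $\theta$ is not contained in any finite set of summands, and it is not finitely generated. Being a subgroup of a free abelian group, it is free abelian of infinite rank.
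\end{proof}

\end{document}
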